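\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
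\DeclareMathOperator{\Law}{Law}

\begin{document}

\title[Cutoff for spread shuffles]{Cutoff for spread shuffles: from the permuton limit to the mixing time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A random permutation of $n$ cards is called spread if, for every $k$, any $k$ given cards land in $k$ given positions with at most $C^k$ times the uniform probability. We prove that two cards control the mixing of every spread shuffle. Up to parity, the deck is mixed after $(1+o(1))\log n/\log(1/\theta)+o(\log n)$ steps, where $\theta$ is the decay rate of two-card correlations. No reversibility, symmetry or product structure is assumed. If pairs of cards move independently up to a polynomially small error, and a single card decorrelates at a non-degenerate rate, then the bound is attained and there is cutoff. For the Mallows model with $q=e^{-\beta/n}$, and for a large class of the $g$-random permutations of Jasi\'nska and R\'ath, we deduce cutoff at time $\log n/(2\log(1/\rho))$, where $\rho$ is the maximal correlation of the limiting permuton.
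\end{abstract}

\maketitle

\section{Introduction}

A random permutation of $[n]=\{1,\dots,n\}$ is a recipe for rearranging a deck of $n$ cards. In the Mallows model \cite{Mallows} and the $k$-card-minimum model \cite{Travers}, the new deck is built by biased draws from the old one. Jasi\'nska and R\'ath \cite{JR} placed both models in one family indexed by a function $g$. They found the permuton limit \cite{HKMRS} of each member, extending a theorem of Starr \cite{Starr}, and showed that under strong bias this limit concentrates on a band with logistic cross-section.

The permuton records what one shuffle remembers of the original order. We ask how many shuffles it takes to forget that order, and whether the answer can be read off from the permuton. A permuton describes one typical card with $o(1)$ precision, while total variation distance sees all $n!$ arrangements, so a principle connecting a few cards to the whole deck is needed.

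Sharp mixing times on the symmetric group $S_n$ have mostly been found one family at a time, using conjugacy invariance \cite{DS,BS}, an explicit description of the iterated shuffle \cite{BD,Sellke}, or monotonicity \cite{Lacoin}. The closest general result is due to Keevash and Lifshitz \cite{KL}. They show that a \emph{global} shuffle (essentially, a spread one) whose density has $L^2$ norm at most $\exp(cn^{1-1/M})$, where $M<\log n$ and $c$ is small, mixes in $M$ steps. Their bounds do not locate the mixing time of a given shuffle on the scale $\log n$, and they do not reach densities of size $C^n$ with $C$ large. As they point out, the subgroup $S_{n/2}\times S_{n/2}$ is global and is an obstacle to going further. Densities of size $C^n$ are exactly the ones that come with a non-uniform, smooth permuton limit.

In Theorem \ref{thm_two} we bound the mixing time and the second eigenvalue of \emph{every} spread shuffle in terms of the motion of two cards, with the best possible constants. Theorem \ref{thm_cutoff} turns this into a criterion for cutoff which, apart from spreadness, involves only the one- and two-card marginals of a single step. In Theorem \ref{thm_permuton} we express the cutoff time through the permuton limit, and Corollary \ref{cor_g} applies this to the models of \cite{JR}. For the Mallows model with a large parameter, the constant is governed by the variance of the logistic band.

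\section{Statements of main results}

We write $(n)_k=n(n-1)\cdots(n-k+1)$. The \emph{density} of a measure $\nu$ on $S_n$ is the function $n!\,\nu$.

\begin{definition}[Spread measure]
Let $C\geq2$. A measure $\nu$ on $S_n$ is \emph{$C$-spread} if
\begin{equation}
\nu\big(\{\sigma:\sigma(i_1)=j_1,\dots,\sigma(i_k)=j_k\}\big)\leqslant \frac{C^k}{(n)_k}
\end{equation}
for all $0\leqslant k\leqslant n$, all distinct $i_1,\dots,i_k$ and all distinct $j_1,\dots,j_k$.
\end{definition}

This is $O(1/n)$-spreadness in the sense of the theory of thresholds, cf.\ \cite{FKNP}. A $C$-spread measure has density at most $C^n$. The property is preserved by inversion, by passing to a smaller measure, and by convolution with any probability measure on either side.

\begin{definition}[Mixing time]
Let $Q$ be a probability measure on $S_n$, let $\sigma_1,\sigma_2,\dots$ be i.i.d.\ with law $Q$, and let $\pi_t=\sigma_t\cdots\sigma_1\sim Q^{*t}$. Let $U_t$ be the measure with density $1+(\E\sgn\sigma_1)^t\sgn$. We define
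\[
\dist(t)=\|Q^{*t}-U_t\|_{\mathrm{TV}},\qquad \tmix(\eps)=\min\{t:\dist(t)\leqslant\eps\}.
\]
Let $\Lambda(Q)$ be the spectral radius of the transition operator of $(\pi_t)$ on the orthogonal complement of the functions $1$ and $\sgn$.
\end{definition}

The measure $U_t$ is uniform on each parity class and gives these classes the same masses as $Q^{*t}$. It is needed because $Q$ may be supported on the alternating group. If $|\E\sgn\sigma_1|^t\to0$, then $\dist(t)$ is the distance from the uniform measure up to $o(1)$. The function $\dist$ is non-increasing.

\begin{definition}[One and two cards]\label{def_cards}
Let $\sigma\sim Q$. On functions on $[n]$ and on $[n]^2$ we define
\[
P\phi(i)=\E\,\phi(\sigma(i)),\qquad \widetilde TF(i,j)=\E\, F(\sigma(i),\sigma(j)).
\]
Let $\rho(Q)$ be the spectral radius of $P$ on the functions of mean zero. Let $\cH$ be the space of functions on $[n]^2$ that vanish on the diagonal and have zero row and column sums, and let $\theta(Q)$ be the spectral radius of $\widetilde T$ on $\cH$. Finally, let
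\[
\kappa(Q)=\frac1{n^2}\sum_{i\neq j}\big\|\Law(\sigma(i),\sigma(j))-\Law(\sigma(i))\otimes\Law(\sigma(j))\big\|_{\mathrm{TV}}.
\]
\end{definition}

In the statements below, $Q_n$ is a probability measure on $S_n$ and $C$ does not depend on $n$.

\begin{theorem}[Two cards control the deck]\label{thm_two}
Let $Q_n$ be $C$-spread. Let $\vartheta_n\in(0,1)$ satisfy $\vartheta_n\geq\theta(Q_n)$ and $\inf_n\vartheta_n>0$. Then for every $\eps\in(0,1)$ we have
\begin{equation}\label{eq_two}
\tmix(\eps)\leqslant(1+o(1))\,\frac{\log n}{\log(1/\vartheta_n)}
\qquad\text{and}\qquad
\Lambda(Q_n)\leqslant\vartheta_n^{\,1/2-o(1)} .
\end{equation}
\end{theorem}

Note that $\vartheta_n$ may tend to $1$ at any speed. The second bound says that, parity aside, a spread generating set defines an expander as soon as its action on pairs does. One card would not be enough: the uniform measure on the wreath product $S_{n/2}\wr S_2$ is spread and has $\rho=0$, but it never mixes.

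Our second result shows that both constants in \eqref{eq_two} are attained on a large class.

\begin{theorem}[Cutoff criterion]\label{thm_cutoff}
Let $Q_n$ be $C$-spread. Assume that $\kappa(Q_n)=O(n^{-a})$ for some $a>0$ and that $\rho(Q_n)\to\rho\in(0,1)$. Then $\Lambda(Q_n)\to\rho$, and
\begin{equation}\label{eq_cutoff}
\tmix(\eps)=(1+o(1))\,\frac{\log n}{2\log(1/\rho)},\qquad \eps\in(0,1).
\end{equation}
\end{theorem}

The right-hand side of \eqref{eq_cutoff} does not depend on $\eps$, which is the meaning of \emph{cutoff}. The statement $\Lambda(Q_n)\to\rho$ is an asymptotic analogue of Aldous' spectral gap identity for transposition shuffles, proved in \cite{CLR}.

\begin{remark}[Pile shuffles]
Cut the deck into a fixed number $m$ of equal piles, and let $Q_n$ be uniform on the permutations that move prescribed numbers of cards from each pile to each pile. Then $Q_n$ is $em$-spread, $\kappa(Q_n)=O(1/n)$, and $\rho(Q_n)$ is the second largest modulus of an eigenvalue of the $m\times m$ matrix of proportions. Such shuffles were studied in \cite{NW}, and the two-pile case of \eqref{eq_cutoff} is proved in \cite{ABBHKS}.
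\end{remark}

\begin{remark}[A rate is needed]
Let $Q_n$ be as in Theorem \ref{thm_cutoff}, and replace each step by a uniform permutation with probability $(\log n)^{-1/2}$. The new shuffle is spread, $\kappa\to0$, and the limit $\rho$ is unchanged. However, it mixes in $O(\sqrt{\log n})$ steps.
\end{remark}

A \emph{permuton} is a probability measure $\mu$ on $[0,1]^2$ with uniform marginals. We denote its c.d.f.\ by $F_\mu$. For $\sigma\in S_n$ we let $F_\sigma(\frac in,\frac jn)=\frac1n|\{t\leqslant i:\sigma(t)\leqslant j\}|$ and interpolate bilinearly.

\begin{definition}[Spectral radius of a permuton]
Let $(X,Y)\sim\mu$. We denote by $\rho(\mu)$ the spectral radius of $\phi\mapsto\E(\phi(Y)\,|\,X=\cdot\,)$ on the mean zero functions in $L^2[0,1]$. If $\mu$ is symmetric, this is the maximal correlation of $X$ and $Y$.
\end{definition}

\begin{definition}[Smooth measure]
We call $Q$ \emph{$b$-smooth} if $Q(\pi')\leqslant e^{b/n}Q(\pi)$ whenever $\pi'$ arises from $\pi$ by exchanging two adjacent positions or two adjacent values.
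\end{definition}

\begin{theorem}[The permuton determines the mixing time]\label{thm_permuton}
Let $Q_n$ be $b$-smooth for a fixed $b$, and let $\sigma^{(n)}\sim Q_n$. Assume that $F_{\sigma^{(n)}}\to F_\mu$ pointwise in probability for a permuton $\mu$, and that $\max_{i,j}\Var F_{\sigma^{(n)}}(\frac in,\frac jn)=O(n^{-a})$ for some $a>0$. Then $\rho(\mu)<1$. If $\rho(\mu)>0$, then \eqref{eq_cutoff} holds with $\rho=\rho(\mu)$, also when $U_t$ is replaced by the uniform measure.
\end{theorem}

\begin{definition}[$g$-random permutation, \cite{JR}]\label{def_g}
Let $g\in C^1[0,1]$ decrease strictly from $1$ to $0$, and let $w_m=g(\frac mn)-g(\frac{m+1}n)$. Take independent $V_1,\dots,V_n$ with $\PP(V_i=m)=w_m/g(\frac{i-1}n)$ for $i-1\leqslant m\leqslant n-1$. For $i=1,\dots,n$ in turn, let $\sigma(i)$ be the unused value that has exactly $V_i-(i-1)$ unused values below it. The law of $\sigma$ is denoted by $\mathrm{PERM}(g,n)$.
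\end{definition}

By \cite[Theorem 2.8]{JR}, these permutations converge in probability to the permuton $\mu_g$ with density
\begin{equation}\label{eq_fg}
f_g(x,y)=\frac{-g'(V)\,g(V)}{g(x)g(y)},\qquad V=u^{-1}(u(x)+u(y)),\qquad u(x)=\int_0^x\frac{\mathrm dz}{g(z)}.
\end{equation}
The choice $g(x)=(e^{\beta(1-x)}-1)/(e^\beta-1)$ gives the Mallows model with $q=e^{-\beta/n}$, and we then write $\mu_\beta$ for $\mu_g$.

\begin{corollary}[Cutoff for $g$-random and Mallows shuffles]\label{cor_g}
Assume that $g'<0$ on $[0,1]$, that $\log(-g')$ is Lipschitz, and that $g(x)\not\equiv1-x$. Then $\rho(\mu_g)\in(0,1)$, and repeated shuffling by $\mathrm{PERM}(g,n)$ has total variation cutoff at time
\[
\frac{\log n}{2\log(1/\rho(\mu_g))}.
\]
This includes the Mallows model for every $\beta\neq0$. Moreover,
\begin{equation}\label{eq_band}
\frac1{2\log(1/\rho(\mu_\beta))}=(1+o(1))\,\frac{3\beta^2}{\pi^4},\qquad\beta\to\infty.
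\end{equation}
\end{corollary}

\begin{remark}[Scope]
The $k$-card-minimum model with $k\geq2$ is not covered. There $g'(1)=0$ and the top card stays on top with probability at least $1/2$, so the model is not spread. In \eqref{eq_band} we let $n\to\infty$ first, as in \cite[Theorem 2.14]{JR}. We do not determine the cutoff window.
\end{remark}

The main step in the proof of Theorem \ref{thm_two} is Proposition \ref{prop_density}. It says that after a bounded number $L$ of shuffles the density is typically at most $e^{xn}$ with $x$ roughly $\theta^L$, whatever constraints are hidden in a single shuffle. This brings the walk into the range of the hypercontractive estimates of \cite{KL}. The constant factor lost in those estimates is then lost only once in every $L$ steps, so it disappears as $L\to\infty$.

\section{Two-card estimates and harmonic analysis}

This section collects the tools used later. On a finite set, norms, inner products and $\avg$ refer to the uniform probability measure, and $\|\cdot\|$ is the $L^2$ norm or the corresponding operator norm. The letter $K$ denotes a constant that depends only on $C$ and may change from line to line.

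Since our operators need not be self-adjoint, we need the following estimate, which is of a known type (see \cite{Gil}).

\begin{lemma}[Uniform spectral radius formula]\label{lem_gelfand}
For all $H,\eps>0$ there is $K'$ such that every matrix $A$ with $\|A\|_{\HS}\leqslant H$ and spectral radius at most $\varrho$ satisfies $\|A^t\|\leqslant K'(\varrho+\eps)^t$ for all $t\geq0$.
\end{lemma}

\begin{proof}
In a Schur basis the entries of $A$ are bounded in modulus by those of $\varrho I+N$, where $N$ is non-negative and strictly upper triangular and $\|N\|_{\HS}\leqslant H$. Let $b_k(j)$ be the Euclidean norm of the $j$th column of $N^k$. By Cauchy--Schwarz, $b_{k+1}(j)^2\leqslant b_1(j)^2\sum_{i<j}b_k(i)^2$. Hence
\[
\|N^k\|_{\HS}^2\leqslant\sum_{j_1<\dots<j_k}b_1(j_1)^2\cdots b_1(j_k)^2\leqslant H^{2k}/k!\,,\qquad k\geq 1.
\]
Thus $\|N^k\|\leqslant K'\eps^k$ for all $k\geq0$, and it remains to expand $(\varrho I+N)^t$.
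\end{proof}

Let $Q$ be $C$-spread and $\sigma\sim Q$. The one- and two-card densities satisfy
\begin{equation}\label{eq_p}
\begin{aligned}
p_1(i,k)&:=n\,\PP(\sigma(i)=k)\leqslant C,\\
p_2(i,j;k,l)&:=n^2\,\PP(\sigma(i)=k,\ \sigma(j)=l)\,\ind[i\neq j]\leqslant 2C^2 .
\end{aligned}
\end{equation}
Let $\cH_0\supset\cH$ be the space of all functions on $[n]^2$ with zero row and column sums. The orthogonal projections $J_0$ onto $\cH_0$ and $J$ onto $\cH$ commute with $\widetilde T$. We put $T=\widetilde TJ$, and we let $P_0$ be $P$ composed with the projection onto the mean zero functions. The spectral radii of $T$ and $P_0$ are $\theta(Q)$ and $\rho(Q)$. On $\cH$ the operator $\widetilde T$ has kernel $p_2$. So $\|T\|_{\HS}\leqslant2C^2$ and $\|P_0\|_{\HS}\leqslant C$, and Lemma \ref{lem_gelfand} applies to both.

\begin{lemma}[Removing the diagonal]\label{lem_diag}
Let $n\geq3$. Every $G\in\cH_0\ominus\cH$ equals $J_0G'$, where $G'$ is supported on the diagonal and $\|G'\|_1\leqslant2\|G\|/\sqrt n$. Consequently, for $F,F'\in\cH_0$ and $t\geq1$,
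\begin{equation}\label{eq_diag}
\big|\langle\widetilde T^tF,F'\rangle-\langle T^tF,F'\rangle\big|\leqslant 4\|F\|_\infty\|F'\|_\infty/n .
\end{equation}
\end{lemma}

\begin{proof}
A function in $\cH_0$ lies in $\cH$ exactly when it is orthogonal to $J_0G'$ for every $G'$ supported on the diagonal. So these $J_0G'$ make up $\cH_0\ominus\cH$. The row average and the column average of such a $G'$ both have squared norm $\|G'\|^2/n$. Therefore $\|J_0G'\|^2\geq(1-2/n)\|G'\|^2\geq\|G'\|^2/4$, while $\|G'\|_1\leqslant\|G'\|/\sqrt n$. This is the first claim. By duality it gives $\|F-JF\|\leqslant2\|F\|_\infty/\sqrt n$. The difference in \eqref{eq_diag} equals $\langle\widetilde T^t(F-JF),F'-JF'\rangle$, and the second claim follows.
\end{proof}

We call a partition of $[n]$ \emph{$\gamma$-thick} if each part has at least $\gamma n$ elements. For partitions $\cA,\cA'$ and $\pi\in S_n$ let
\begin{equation}\label{eq_chi}
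\chi^2_{\cA,\cA'}(\pi)=\sum_{A\in\cA}\sum_{A'\in\cA'}\frac{|\pi(A)\cap A'|^2}{|A|\,|A'|}-1 .
\end{equation}

\begin{lemma}[Contingency tables]\label{lem_table}
If $\cA,\cA'$ are $\gamma$-thick and $L\geq1$, then
\[
\E\,\chi^2_{\cA,\cA'}(\pi_{L+2})\leqslant16C^4\|T^L\|+4/(\gamma^2n).
\]
\end{lemma}

\begin{proof}
Let $F_{\cA}=\sum_{A\in\cA}\frac n{|A|}\ind_{A\times A}-1$. Then $F_\cA\in\cH_0$, $\|F_\cA\|_1\leqslant2$ and $\|F_\cA\|_\infty\leqslant1/\gamma$. The expectation in question equals
\[
\langle\widetilde T^{L+2}F_{\cA'},F_\cA\rangle=\langle\widetilde T^LF,F'\rangle,\qquad F=\widetilde TF_{\cA'},\quad F'=\widetilde T^*F_\cA .
\]
The functions $F,F'\in\cH_0$ are bounded by $1/\gamma$, and by \eqref{eq_p} they are bounded by $4C^2$ off the diagonal. Hence $\|JF\|,\|JF'\|\leqslant4C^2$, and \eqref{eq_diag} applies.
\end{proof}

We turn to functions $f$ on $S_n$. For a partition $\lambda$ of the integer $n$, let $f^\lambda$ be the $\lambda$-isotypic component of $f$, and let $f^{=d}=\sum_{\lambda_1=n-d}f^\lambda$. For a measure $\nu$, let $\widehat\nu(\lambda)$ be the integral against $\nu$ of the irreducible unitary representation $\lambda$. If $f$ is the density of $\nu$, then
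\begin{equation}\label{eq_planch}
\dim\lambda\cdot\|\widehat\nu(\lambda)\|^2\leqslant\dim\lambda\cdot\|\widehat\nu(\lambda)\|_{\HS}^2=\|f^\lambda\|^2 .
\end{equation}
Convolution with $\nu$ on either side multiplies the norm of a $\lambda$-component by at most $\|\widehat\nu(\lambda)\|$. Multiplication by $\sgn$ exchanges $\lambda$ with its conjugate $\lambda'$. The \emph{level} of $\lambda$ is $\ell(\lambda)=n-\max\{\lambda_1,\lambda_1'\}$.

Write $f^\tau(\pi)=f(\pi\tau)$. By \cite{DS}, averaging over all transpositions acts on the $\lambda$-component as the scalar $\binom n2^{-1}\sum_a\big[\binom{\lambda_a}2-\binom{\lambda'_a}2\big]\leqslant\frac{\lambda_1-1}{n-1}$. Therefore
\begin{equation}\label{eq_dirichlet}
\cE(f):=\avg_{i\neq j}\|f-f^{(i\,j)}\|^2\geq\frac2n\sum_dd\,\|f^{=d}\|^2 .
\end{equation}

We also use the standard bound
\begin{equation}\label{eq_dim}
\dim\lambda\geq\Big(\frac n{8k}\Big)^k\qquad\text{for integers }1\leqslant k\leqslant\min\{\ell(\lambda),n/8\}.
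\end{equation}
To check it, assume $\lambda_1\geq\lambda_1'$. If $\lambda_1\geq n/8$, pass to a subdiagram made of the first row and $k$ further boxes. It has at least $\binom{\lambda_1}k$ standard tableaux, since we may start the first row with $1,\dots,k$ and put any $k$ of the other entries below. If $\lambda_1<n/8$, the hook formula gives $\dim\lambda\geq(4/e)^n\geq e^{n/(8e)}\geq(n/8k)^k$.

The one deep external input is the following theorem, which builds on \cite{KLM}.

\begin{theorem}[Level-$d$ inequality, {\cite[Theorem 4.1]{KL}}]\label{thm_KL}
Let $C>1$ and $\gamma_2>\gamma_1>0$, and let $f:S_n\to\mathbb R$. Assume that for every $k\geq0$, the restriction of $f$ to each non-empty set $\{\sigma:\sigma(i_1)=j_1,\dots,\sigma(i_k)=j_k\}$ has $L^1$ norm at most $C^k\gamma_1$ and $L^2$ norm at most $C^k\gamma_2$. Then
\[
\|f^{=d}\|^2\leqslant\gamma_1^2\Big(\frac{10^6C^2\log(\gamma_2/\gamma_1)}d\Big)^d,\qquad 1\leqslant d\leqslant\min\big\{\tfrac14\log(\gamma_2/\gamma_1),\,10^{-5}n\big\}.
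\]
\end{theorem}

\section{The density after a bounded number of shuffles}

Our goal here is the following statement.

\begin{proposition}[Decay of the density]\label{prop_density}
There is $K=K(C)$ such that the following holds for all $x,\eta\in(0,1)$ and $n\geq n_0(C,x,\eta)$. Let $Q$ be a $C$-spread probability measure with $\|T^L\|\leqslant\eta$ for some $L\geq1$. Then there is a measure $\nu\leqslant Q^{*(L+5)}$ of mass at least $1-K\eta/x$ whose density is at most $e^{xn}$.
\end{proposition}

We first show that a typical card remains nearly uniform after all cards outside a small random set have been revealed (Lemma \ref{lem_reveal}). This bounds the joint density of the revealed cards (Lemma \ref{lem_lsi}). One more shuffle then removes whatever information was hidden in the unrevealed cards (Lemma \ref{lem_hidden}). Following one card while others are revealed is familiar from the entropy technique of Morris \cite{Morris}.

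The difficulty in the first step is that the conditional law of a card may depend on the unrevealed set in an arbitrary way, and consecutive shuffles share this set. The next lemma shows that this dependence can pass through a shuffle of density at most $C^n$ only by way of a fixed partition with boundedly many parts.

\begin{definition}[Linked random functions]\label{def_linked}
Fix $s\in[n]$. For each $s$-set $B\subset[n]$, let $\mathsf V_B$ and $\mathsf U_B$ be laws of random functions on $B$. Let $\sigma$ be a random permutation and let $B$ be an independent uniform $s$-set. Given $\sigma$ and $B$, draw $v\sim\mathsf V_B$ and $u\sim\mathsf U_{\sigma(B)}$ independently. We say that $(\sigma,B,v,u)$ is \emph{linked} by $\mathsf V$ and $\mathsf U$.
\end{definition}

In that case $(\sigma^{-1},\sigma(B),u,v)$ is linked by $\mathsf U$ and $\mathsf V$. For a partition $\cA$ of $[n]$ and a function $v$ on $B$, let $\Pi_\cA v$ be obtained by averaging $v$ over each set $A\cap B$, $A\in\cA$.

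\begin{lemma}[Decoupling]\label{lem_decouple}
For all $\alpha,\eps\in(0,1)$ there are $\gamma>0$ and $n_0$, depending only on $C,\alpha,\eps$, with the following property. Let $n\geq n_0$ and $s\geq\alpha n$, and let $\mathsf V$ be a family of laws of $[0,1]$-valued functions. Then there is a $\gamma$-thick partition $\cA$ such that
\[
\E\big|\langle v-\Pi_\cA v,\ u\circ\sigma\rangle_B\big|\leqslant\eps
\]
whenever $(\sigma,B,v,u)$ is linked by $\mathsf V$ and a $[0,1]$-valued family $\mathsf U$, and $\sigma$ has density at most $C^n$.
\end{lemma}

\begin{proof}
Put $\delta=\alpha\eps/4$. Choose an integer $r$ with $(2e^2/(r\delta^3))^\delta\leqslant1/(2C)$, and put $\zeta=\delta/(3r2^r)$.

\emph{Step 1: the partition.} We find $\cA$ such that $w=v-\Pi_\cA v$ satisfies
\begin{equation}\label{eq_diffuse}
\E|\langle w,\psi\rangle_B|\leqslant3\zeta\qquad\text{for every deterministic }\psi:[n]\to[-1,1].
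\end{equation}
By convexity it is enough to consider $\psi$ with values $\pm1$. We use an energy increment as in \cite{FK}, starting from the trivial partition. If $\E|\langle w,\psi\rangle_B|>\zeta$ for some such $\psi$, we refine $\cA$ by the level sets of $\psi$. This increases $\E\|\Pi_\cA v\|^2\in[0,1]$ by at least $\E\langle w,\psi\rangle_B^2>\zeta^2$. The process therefore stops with at most $m=2^{1/\zeta^2}$ parts.

Let $\gamma=\alpha\zeta/m$, and merge all parts smaller than $\gamma n$ into the largest part. They contain at most $\zeta s$ points in total, so $\Pi_\cA v$ changes by at most $2\zeta$ in $L^1(B)$. This proves \eqref{eq_diffuse}.

\emph{Step 2: many copies.} Given $\sigma$, take $r$ independent copies $(B_a,w_a,u_a)$ of $(B,w,u)$, and extend all functions to $[n]$ by zero. The pairs $(B_a,w_a)$ are i.i.d.\ and independent of $\sigma$. Let $X_a=\frac1n\sum_iw_a(i)u_a(\sigma(i))$. It is enough to prove $\E|X_1|\leqslant4\delta$.

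Let $\Omega$ run over the $2^r$ cells of the Venn diagram of $B_1,\dots,B_r$, and let
\[
\Delta=\frac1n\sum_\Omega\sum_{a\neq b}\Big|\sum_{i\in\Omega}w_a(i)w_b(i)\Big| .
\]
Since $w_a$ vanishes off $B_a$, each inner sum is either zero or of the form $\sum_iw_a(i)\psi(i)$, where $|\psi|\leqslant1$ and $\psi$ depends only on the pairs $(B_c,w_c)$ with $c\neq a$. By \eqref{eq_diffuse} we get $\E\Delta\leqslant3r^22^r\zeta$, so $\PP(\Delta>r)\leqslant\delta$.

Fix $\xi\in\{\pm1\}^r$ and put $\Phi(i,j)=\frac1r\sum_a\xi_aw_a(i)u_a(j)$. Write $\Omega(i)$ for the cell containing $i$, and let
\[
\Gamma=\{(i,j):j\in\sigma(\Omega(i)),\ \Phi(i,j)>\delta\}.
\]
If $\Delta\leqslant r$, then expanding the square and summing over $i\in\Omega$ first gives
\begin{equation}\label{eq_gamma}
\sum_{(i,j)\in\Gamma}\frac1{|\Omega(i)|}\leqslant\frac1{\delta^2}\sum_{\Omega\neq\emptyset}\ \avg_{j\in\sigma(\Omega)}\sum_{i\in\Omega}\Phi(i,j)^2\leqslant\frac{rn+n\Delta}{\delta^2r^2}\leqslant\frac{2n}{r\delta^2}.
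\end{equation}

\emph{Step 3: change of measure.} Let $E_\xi$ be the event that $\Delta\leqslant r$ and that $(i,\sigma(i))\in\Gamma$ for at least $k=\lceil\delta n\rceil$ indices $i$.

Suppose first that $\sigma$ is uniform, and condition on all $B_a,w_a,\sigma(B_a),u_a$. This determines $\Delta$ and $\Gamma$, and $\sigma$ then consists of independent uniform bijections $\Omega\to\sigma(\Omega)$. Since $(N)_l\geq(N/e)^l$, the graph of $\sigma$ contains $k$ given pairs $(i,j)\in\Gamma$ with probability at most $\prod e/|\Omega(i)|$. By \eqref{eq_gamma} and a union bound, $E_\xi$ has probability at most
\[
\frac1{k!}\Big(\frac{2en}{r\delta^2}\Big)^k\leqslant\Big(\frac{2e^2}{r\delta^3}\Big)^{\delta n}\leqslant(2C)^{-n}.
\]
Under the true law of $\sigma$ we therefore have $\PP(E_\xi)\leqslant2^{-n}$.

Suppose that $\Delta\leqslant r$ and that no $E_\xi$ occurs. Choosing $\xi_a$ to be the sign of $X_a$ gives $\frac1r\sum_a|X_a|=\avg_i\Phi(i,\sigma(i))\leqslant2\delta$. Hence $\E|X_1|\leqslant3\delta+2^{r-n}\leqslant4\delta$ for large $n$.
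\end{proof}

For $B\subset[n]$ let $S_B$ be the group of permutations fixing every point outside $B$, and let $f_B=\avg_{\tau\in S_B}f^\tau$. If $f$ is the density of a random permutation, then $f_B$ is the density of its restriction to $B^c$. If $f$ is $C$-spread, then so is $f_B$.

\begin{lemma}[One card given most of the others]\label{lem_reveal}
Let $Q$ be $C$-spread with $\|T^L\|\leqslant\eta$, and let $f$ be the density of $Q^{*(L+4)}$. Let $B$ be a uniform $s$-set, where $s\geq\alpha n$. For $n\geq n_0(C,\alpha,\eta)$ we have
\[
\E\avg_{i\in B}\big\|\sqrt{f_{B\setminus\{i\}}}-\sqrt{f_B}\,\big\|^2\leqslant K\eta ,
\]
where $K$ does not depend on $\alpha$.
\end{lemma}

\begin{proof}
Let $\sigma',\sigma''\sim Q$ and $\sigma\sim Q^{*(L+2)}$ be independent of each other and of $B$, and let $\pi=\sigma''\sigma\sigma'$. Put $B_1=\sigma'(B)$, $B_2=\sigma(B_1)$ and $B_3=\sigma''(B_2)$. Let $\cF$ be generated by $B$, $\sigma'|_{B^c}$, $\sigma$ and $\sigma''|_{B_2^c}$. The sets $B_1,B_2,B_3$ and the restriction $\pi|_{B^c}$ are $\cF$-measurable. Given $\cF$, the permutations $\sigma'$ and $\sigma''$ are independent, and each has law $Q$ conditioned on its own revealed restriction.

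For $i\in B$ and $l\in B_3$ define functions $v_i$ on $B_1$ and $u_l$ on $B_2$ by
\[
v_i(j)=s\,\PP(\sigma'(i)=j\,|\,\cF),\qquad u_l(j)=s\,\PP(\sigma''(j)=l\,|\,\cF).
\]
Both arrays have average $1$ in each of their two indices, and
\[
k(i,l):=s\,\PP(\pi(i)=l\,|\,\cF)=\langle v_i,u_l\circ\sigma\rangle_{B_1}.
\]
The ratio $f_{B\setminus\{i\}}/f_B$ is $s$ times the conditional probability mass function of $\pi(i)$ given $B$ and $\pi|_{B^c}$, so it is a conditional expectation of $k$. Since $y\mapsto(\sqrt y-1)^2$ is convex, it suffices to show that
\begin{equation}\label{eq_hell}
\E\big(\sqrt{k(i,l)}-1\big)^2\leqslant K\eta .
\end{equation}
Here and below, $i\in B$ and $l\in B_3$ are uniform and independent given $\cF$. Note that $(\sigma,B_1,v_i,u_l)$ is linked in the sense of Definition \ref{def_linked}.

\emph{Truncation.} Let $H$ denote Shannon entropy. Since $H(\sigma')\geq\log n!-n\log C$ and $H(\sigma'|_{B^c})\leqslant\log(n!/s!)$, for each fixed $B$ we have
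\[
\sum_{i\in B}H\big(\sigma'(i)\,\big|\,\sigma'|_{B^c}\big)\geq H(\sigma')-H(\sigma'|_{B^c})\geq\log s!-n\log C .
\]
Therefore $\E\avg_jv_i(j)\log v_i(j)\leqslant1+\alpha^{-1}\log C$. The same holds for $u_l$, because $B_2$ is independent of $\sigma''$. So there is $R=R(C,\alpha,\eta)$ such that $\bar v=\min\{v_i,R\}$ and $\bar u=\min\{u_l,R\}$ satisfy $\E\|v_i-\bar v\|_1\leqslant\eta$ and $\E\|u_l-\bar u\|_1\leqslant\eta$. If $S$ is any $\cF$-measurable doubly stochastic operator, then
\begin{equation}\label{eq_trunc}
\E\big|\langle v_i,Su_l\rangle-\langle\bar v,S\bar u\rangle\big|\leqslant\E\langle v_i-\bar v,Su_l\rangle+\E\langle v_i,S(u_l-\bar u)\rangle\leqslant2\eta ,
\end{equation}
where we averaged over $l$ in the first term and over $i$ in the second.

\emph{Projection.} Apply Lemma \ref{lem_decouple} with $\eps=\eta/R^2$ to $(\sigma,B_1,\bar v/R,\bar u/R)$, obtaining a partition $\cA$. Apply it again to $(\sigma^{-1},B_2,\bar u/R,\Pi_\cA\bar v/R)$, obtaining $\cA'$. Both partitions are deterministic and $\gamma$-thick with $\gamma=\gamma(C,\alpha,\eta)$. Together with two uses of \eqref{eq_trunc}, this gives
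\begin{equation}\label{eq_L1}
\E|k(i,l)-\tilde k(i,l)|\leqslant6\eta,\qquad\text{where}\quad\tilde k(i,l)=\langle\Pi_\cA v_i,(\Pi_{\cA'}u_l)\circ\sigma\rangle_{B_1}.
\end{equation}
We can write $\tilde k(i,l)=\avg_{j\in B_1,\,j'\in B_2}v_i(j)\,m(j,j')\,u_l(j')$, where
\[
m(j,j')=\frac{s\,|\sigma(A\cap B_1)\cap A'|}{|A\cap B_1|\,|A'\cap B_2|}\qquad\text{for }j\in A\in\cA,\ j'\in A'\in\cA'.
\]
By Jensen's inequality, with empty intersections omitted from the sum,
\[
\avg_{i,l}\big(\tilde k(i,l)-1\big)^2\leqslant\avg_{j,j'}\big(m(j,j')-1\big)^2=\sum_{A,A'}\frac{|\sigma(A\cap B_1)\cap A'|^2}{|A\cap B_1|\,|A'\cap B_2|}-1 .
\]
The right-hand side is at most $1/\gamma$. Given $\sigma$, the set $B_1$ is uniform. So each cardinality here is hypergeometric, with variance at most $n$ and mean $s/n$ times the corresponding cardinality in $\chi^2_{\cA,\cA'}(\sigma)$. The partitions are $\gamma$-thick, so Chebyshev's inequality and Lemma \ref{lem_table} yield
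\begin{equation}\label{eq_L2}
\E\big(\tilde k(i,l)-1\big)^2\leqslant\E\,\chi^2_{\cA,\cA'}(\sigma)+o(1)\leqslant16C^4\eta+o(1),
\end{equation}
with error terms depending only on $n,\alpha,\gamma$.

Finally, $(\sqrt k-1)^2\leqslant\min\{|k-1|,(k-1)^2\}\leqslant4(\tilde k-1)^2+2|k-\tilde k|$. Thus \eqref{eq_hell} follows from \eqref{eq_L1} and \eqref{eq_L2}.
\end{proof}

Lemma \ref{lem_reveal} only controls Hellinger distances, which do not notice a set of $n/\log n$ predictable cards. Spreadness closes this gap, through a log-Sobolev type inequality without the usual factor $\log n$.

\begin{lemma}[Large values of a spread density]\label{lem_lsi}
Let $x\in(0,1)$ and let $h$ be the density of a $C$-spread probability measure. Then
\[
\big\|h\,\ind[h>e^{xn}]\big\|_1\leqslant K\,\cE(\sqrt h)/x+2ne^{-xn/4}.
\]
\end{lemma}

\begin{proof}
Let $w=\sqrt h\,\ind[h>e^{xn}]$. Since $w^2\leqslant h$ and $w\leqslant e^{-xn/2}h$, Theorem \ref{thm_KL} applies to $w$ with $\gamma_1=e^{-xn/2}$ and $\gamma_2=1$. Choose $c=c(C)\in(0,10^{-5}]$ with $c\log(10^6C^2/c)\leqslant1/2$, and let $D=\lfloor cxn\rfloor$. For $0\leqslant d\leqslant D$ we obtain
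\[
\|w^{=d}\|^2\leqslant e^{-xn}(10^6C^2/c)^{cxn}\leqslant e^{-xn/2}.
\]
Thus $\|w^{\leqslant D}\|\leqslant ne^{-xn/4}$. Splitting the inner product at degree $D$ gives
\[
\|w\|^2=\langle w,\sqrt h\rangle\leqslant\|w^{\leqslant D}\|+\|w\|\,\|(\sqrt h)^{>D}\|.
\]
Hence $\|w\|^2\leqslant2\|w^{\leqslant D}\|+\|(\sqrt h)^{>D}\|^2$. By \eqref{eq_dirichlet} the last term is at most $\cE(\sqrt h)/(2cx)$.
\end{proof}

Let $\mathsf p(n)=e^{o(n)}$ be the number of partitions of the integer $n$.

\begin{lemma}[Hidden information is destroyed]\label{lem_hidden}
Let $0\leqslant h\leqslant C^n$ with $\|h\|_1\leqslant1$, let $Q$ be a probability measure with density at most $C^n$, and let $B_1,\dots,B_m\subset[n]$ be disjoint. Then
\[
\|Q*h\|^2\leqslant1+\mathsf p(n)\,C^{8n/m}\sum_{a=1}^m\|h_{B_a}\|^2 .
\]
\end{lemma}

\begin{proof}
Large representations are handled by the usual multiplicity argument, cf.\ \cite{Gowers}. If $\dim\lambda>C^{2n}$, then $\|\widehat Q(\lambda)\|^2\leqslant C^{-n}$ by \eqref{eq_planch}. These $\lambda$ contribute at most $C^{-n}\|h\|^2\leqslant1$ to $\|Q*h\|^2$.

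Now let $\dim\lambda\leqslant C^{2n}$. If $\omega_1\otimes\dots\otimes\omega_m$ is an irreducible constituent of the restriction of $\lambda$ to $S_{B_1}\times\dots\times S_{B_m}$, then $\prod_a\dim\omega_a\leqslant C^{2n}$. So $\dim\omega_a\leqslant C^{2n/m}$ for some $a$. Let $\Pi_a^\omega$ be the projection onto the $\omega$-isotypic component for the right action of $S_{B_a}$. These projections commute with each other and with $f\mapsto f^\lambda$. Therefore
\[
\sum_{\dim\lambda\leqslant C^{2n}}\|h^\lambda\|^2\leqslant\sum_{a=1}^m\ \sum_{\dim\omega\leqslant C^{2n/m}}\|\Pi_a^\omega h\|^2 .
\]
With $\chi_\omega$ the character of $\omega$, we have $\Pi_a^\omega h=\dim\omega\cdot\avg_{\tau\in S_{B_a}}\chi_\omega(\tau)h^\tau$. Since $h\geq0$, this gives $|\Pi_a^\omega h|\leqslant(\dim\omega)^2h_{B_a}$ pointwise, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_density}]
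Let $f$ be the density of $Q^{*(L+4)}$, and fix an integer $r\geq2$ with $C^{16/r}\leqslant e^{x/8}$. Consider a set $B$ of size $\lfloor n/r\rfloor$. Put $z=\sqrt{f_B}$ and $e_i=\|z-\sqrt{f_{B\cup\{i\}}}\|$ for $i\in[n]$, and fix $b\in B$. The function $f_{B\cup\{i\}}$ is invariant under $(i\,b)$, so $\|z-z^{(i\,b)}\|\leqslant2e_i$. Writing $(i\,j)=(i\,b)(j\,b)(i\,b)$ when $b\notin\{i,j\}$, we get $\|z-z^{(i\,j)}\|\leqslant4e_i+2e_j$ for all $i\neq j$. Hence $\cE(\sqrt{f_B})\leqslant36\avg_ie_i^2$.

By Lemma \ref{lem_reveal} with $s=\lfloor n/r\rfloor+1$, the mean of $\cE(\sqrt{f_B})$ over uniform $B$ is at most $K\eta$. So there are disjoint sets $B_1,\dots,B_r$ of size $\lfloor n/r\rfloor$ with $\avg_a\cE(\sqrt{f_{B_a}})\leqslant K\eta$.

Let $I(\pi)=\{a:f_{B_a}(\pi)\leqslant e^{xn/8}\}$. The set $\{\pi:a\notin I(\pi)\}$ is $S_{B_a}$-invariant, so it has the same mass under $f$ as under $f_{B_a}$. By Lemma \ref{lem_lsi} and Markov's inequality, for large $n$ the set $\{|I(\pi)|<r/2\}$ has $f$-mass at most $K\eta/x$.

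For each $I\subset[r]$ with $|I|\geq r/2$ let $h^I=f\,\ind[I(\pi)=I]$. If $a\in I$, then $(h^I)_{B_a}\leqslant e^{xn/8}$ and thus $\|(h^I)_{B_a}\|^2\leqslant e^{xn/8}$. Lemma \ref{lem_hidden}, applied with the sets $B_a$, $a\in I$, gives
\[
\|Q*h^I\|^2\leqslant1+r\,\mathsf p(n)\,e^{xn/4}.
\]
There are at most $2^r$ sets $I$, so $h=\sum_IQ*h^I$ satisfies $\|h\|^2\leqslant e^{xn/2}$ for large $n$. Moreover, $h$ is dominated by the density of $Q^{*(L+5)}$ and $\|h\|_1\geq1-K\eta/x$. We let $\nu$ have density $h\,\ind[h\leqslant e^{xn}]$. This costs a further mass of at most $e^{-xn/2}$.
\end{proof}

\section{Two cards control the deck}

We now deduce Theorem \ref{thm_two}. The first lemma follows the spectral estimates of \cite{KL}.

\begin{lemma}[Contraction at every level]\label{lem_fourier}
Let $1/n\leqslant x\leqslant10^{-5}$ and $D=\lfloor xn\rfloor$. Let $\nu$ be a $C$-spread measure with density $f\leqslant e^{xn}$. Then for $1\leqslant d\leqslant D$ and for every $\lambda$, respectively,
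\[
\sum_{\ell(\lambda)=d}\|f^\lambda\|^2\leqslant\Big(\frac{Kxn}d\Big)^d,\qquad\qquad\|\widehat\nu(\lambda)\|^2\leqslant(Kx)^{\min\{\ell(\lambda),D\}}.
\]
\end{lemma}

\begin{proof}
For the first bound, apply Theorem \ref{thm_KL} to $f$ and to $f\cdot\sgn$ with $\gamma_1=1$ and $\gamma_2=e^{4xn}$. If $\ell(\lambda)\leqslant D$, the second bound follows from the first by \eqref{eq_planch} and \eqref{eq_dim}. If $\ell(\lambda)>D$, use $\|f^\lambda\|^2\leqslant e^{xn}\leqslant e^{2D}$ and $\dim\lambda\geq(8x)^{-D}$ instead.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_two}]
Let $M_n=\lceil1/\log(1/\vartheta_n)\rceil$. The measure $Q_n^{*M_n}$ is $C$-spread, its parameters $\theta$ and $\Lambda$ are the $M_n$th powers of those of $Q_n$, and $\vartheta_n^{M_n}$ stays in a compact subset of $(0,1)$. So we may replace $Q_n$ by $Q_n^{*M_n}$ and, passing to subsequences, assume $\vartheta_n\to\vartheta\in(0,1)$.

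Fix $\vartheta_*\in(\vartheta,1)$. By Lemma \ref{lem_gelfand}, for every sufficiently large fixed $L$ we have $\|T^L\|\leqslant\eta:=\vartheta_*^L$ for all large $n$.

\emph{Mixing time.} Fix $\delta\in(0,1/4)$ and take $L$ large in terms of $\delta$. Proposition \ref{prop_density} lets us write
\[
Q_n^{*(L+5)}=(1-\delta)\nu+\delta\nu' ,
\]
where $\nu,\nu'$ are probability measures, and $\nu$ is $2C$-spread with density at most $e^{xn}$ for $x=K\eta/\delta$. By Lemma \ref{lem_fourier} there is $y=K\eta/\delta<1$ such that $\|\widehat\nu(\lambda)\|^2\leqslant y^{\min\{\ell(\lambda),D\}}$. Also, for $1\leqslant d\leqslant D$ the components of level $d$ of the density of $\nu$ have total squared norm at most $n^d$.

Consider $N=\lceil\log n/((1-3\delta)\log(1/y))\rceil$ blocks of $L+5$ steps, and decide independently for each block whether it is drawn from $\nu$ or from $\nu'$. With probability tending to $1$, at least $N'=(1-2\delta)N$ blocks are drawn from $\nu$. Given such a sequence of decisions, let $h$ be the density of $\pi_{(L+5)N}$. We use the norm bound for one $\nu$-block and the contraction bound for the other $\nu$-blocks. This gives
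\[
\sum_{\ell(\lambda)\geq1}\|h^\lambda\|^2\leqslant\sum_{d=1}^D\big(ny^{N'-1}\big)^d+e^{xn}y^{D(N'-1)}\longrightarrow0,
\]
since $ny^{N'-1}\to0$ and $D=\lfloor xn\rfloor$. The two components of level $0$ of the density of $Q_n^{*t}$ add up to the density of $U_t$. Averaging over the decisions, we conclude that $\dist((L+5)N)\to0$. Hence
\[
\limsup_{n\to\infty}\frac{\tmix(\eps)}{\log n}\leqslant\frac{L+5}{(1-3\delta)\big(L\log(1/\vartheta_*)-\log(K/\delta)\big)}.
\]
Let $L\to\infty$, then $\delta\to0$ and $\vartheta_*\to\vartheta$.

\emph{Eigenvalues.} We must show $\limsup\Lambda(Q_n)\leqslant\sqrt\vartheta$. Apply Proposition \ref{prop_density} and Lemma \ref{lem_fourier} with $x=\sqrt\eta$. For all $\lambda$ of level at least $2$ we get
\[
\|\widehat Q_n(\lambda)^{L+5}\|\leqslant Kx+K\eta/x=2K\vartheta_*^{L/2}.
\]
Letting $L\to\infty$ and $\vartheta_*\to\vartheta$ settles these $\lambda$.

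An eigenvalue $z\neq0$ at level $1$ satisfies $\E[\xi(\sigma)\,\phi\circ\sigma]=z\phi$, where $\xi$ is $1$ or $\sgn$, and $\phi$ has mean zero and norm $1$. By \eqref{eq_p}, $\|\phi\|_\infty\leqslant C/|z|$. Let $X_t=\langle\phi\circ\pi_t,\phi\rangle$ and $F=\phi\otimes\bar\phi\in\cH_0$. Then $\E[\xi(\pi_t)X_t]=z^t$, and \eqref{eq_diag} gives
\begin{equation}\label{eq_second}
\E|X_t|^2=\langle\widetilde T^tF,F\rangle=\langle T^tF,F\rangle+O\big(|z|^{-4}n^{-1}\big).
\end{equation}
If $|z|\geq\sqrt\vartheta$, it follows that $|z|^{2L}\leqslant\E|X_L|^2\leqslant\vartheta_*^L+O(1/n)$. This settles level $1$.
\end{proof}

\section{Cutoff}

The upper bound in Theorem \ref{thm_cutoff} comes from Theorem \ref{thm_two}. For the lower bound we use an eigenfunction statistic, as in Wilson's method \cite{Wilson}.

\begin{lemma}[Two nearly independent cards]\label{lem_tensor}
If $Q$ is $C$-spread, then $\|T-P_0\otimes P_0\|\leqslant K\sqrt{\kappa(Q)+1/n}$.
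\end{lemma}

\begin{proof}
The kernels $p_2$ and $p_1\otimes p_1$ take values in $[0,2C^2]$, and their $L^1$ distance is $2\kappa(Q)+1/n$. Their $L^2$ distance bounds the operator norm of their difference. Since $(P\otimes P)J=(P_0\otimes P_0)J$, we get $\|T-(P_0\otimes P_0)J\|\leqslant K\sqrt{\kappa(Q)+1/n}$.

It remains to bound $P_0\otimes P_0$ on $\cH_0\ominus\cH$. For $G=J_0G'$ as in Lemma \ref{lem_diag} we have
\[
\|(P_0\otimes P_0)G\|\leqslant\|(P\otimes P)G'\|\leqslant C^2\|G'\|_1\leqslant2C^2\|G\|/\sqrt n .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_cutoff}]
We may assume $a\leqslant1$. Put $A=P_0\otimes P_0$ and $\rho_n=\rho(Q_n)$, and fix $\rho_*>\rho$. By Lemma \ref{lem_gelfand} there is $K'$ such that $\|A^t\|\leqslant K'\rho_*^{2t}$ for all $t\geq0$ and all large $n$. By Lemma \ref{lem_tensor}, $\|T-A\|=O(n^{-a/2})$. Expanding $(A+(T-A))^t$, for $t=O(\log n)$ we obtain
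\begin{equation}\label{eq_perturb}
\|T^t-A^t\|\leqslant K'\Big(\big(\rho_*^2+K'\|T-A\|\big)^t-\rho_*^{2t}\Big)=O\big(t\,n^{-a/2}\rho_*^{2t}\big).
\end{equation}
Taking $t$ fixed and large, and then letting $\rho_*\to\rho$, we see that $\limsup\theta(Q_n)\leqslant\rho^2$. Theorem \ref{thm_two} with $\vartheta_n=\max\{\theta(Q_n),\rho^2\}$ now gives the upper bound in \eqref{eq_cutoff} and $\limsup\Lambda(Q_n)\leqslant\rho$. Since $\Lambda(Q_n)\geq\rho_n$, we have $\Lambda(Q_n)\to\rho$.

For the lower bound let $t=\lfloor c\log n\rfloor$ with $0<c<1/(2\log(1/\rho))$, so that $n\rho_n^{2t}\to\infty$. Let $P\phi=z\phi$, where $|z|=\rho_n$ and $\phi$ has mean zero and norm $1$. Define $X_t$ and $F$ as in \eqref{eq_second}. Then $\E X_t=z^t$ and $AF=\rho_n^2F$. If $\rho_*$ is close enough to $\rho$, the right-hand side of \eqref{eq_perturb} is $o(\rho_n^{2t})$. Hence \eqref{eq_second} gives $\E|X_t|^2=(1+o(1))\rho_n^{2t}$. By Chebyshev's inequality, $|X_t|\geq\rho_n^t/2$ with probability tending to $1$.

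For a uniform $\pi$, Schur orthogonality gives $\E|\langle\phi\circ\pi,\phi\rangle|^2=1/(n-1)$. Since $U_t$ has density at most $2$, the event $|\langle\phi\circ\pi,\phi\rangle|\geq\rho_n^t/2$ has $U_t$-probability tending to $0$. Thus $\dist(t)\to1$.
\end{proof}

\section{The permuton limit and the band structure}

It remains to prove Theorem \ref{thm_permuton} and Corollary \ref{cor_g}.

\begin{proof}[Proof of Theorem \ref{thm_permuton}]
We check the hypotheses of Theorem \ref{thm_cutoff}, writing $\sigma=\sigma^{(n)}$ and assuming $a\leqslant1$.

\emph{Spreadness and parity.} Every transposition is a product of fewer than $2n$ adjacent ones, so it changes $Q_n(\pi)$ by a factor of at most $e^{2b}$. Given the images of $k$ cards, another card therefore goes to any free position with probability at most $e^{2b}/(n-k)$. Thus $Q_n$ is $C$-spread with $C=\max\{2,e^{2b}\}$. Pairing $\pi$ with $\pi\circ(1\,2)$ shows that $\E\sgn\sigma=O(1/n)$, so $U_t$ may be replaced by the uniform measure.

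\emph{One card.} By smoothness, $\log p_1(i,k)$ changes by at most $b/n$ when $i$ or $k$ changes by one. In particular $e^{-b}\leqslant p_1\leqslant e^b$. By the Arzel\`a--Ascoli theorem and the convergence of $\E F_\sigma$, the functions $p_1(\lceil nx\rceil,\lceil ny\rceil)$ converge uniformly to a density of $\mu$. This density is at least $e^{-b}$, so $\rho(\mu)\leqslant1-e^{-b}$.

Let $\mathcal P_0$ be the operator that defines $\rho(\mu)$. Uniform convergence gives $\|P_0^t\|\to\|\mathcal P_0^t\|$ for each $t$, and hence $\limsup\rho(Q_n)\leqslant\rho(\mu)$. Conversely, Lemma \ref{lem_gelfand} gives $\|\mathcal P_0^t\|\leqslant K'(\liminf\rho(Q_n)+\eps)^t$ for all $t$. Therefore $\rho(Q_n)\to\rho(\mu)$.

\emph{Two cards.} Cut $[n]$ into $m=\lceil n^{a/5}\rceil$ intervals of nearly equal length, and put $N_{IH}=|\sigma(I)\cap H|$ for two of these intervals $I,H$. Each $N_{IH}$ is a signed sum of four values of $nF_\sigma$, so its variance is $O(n^{2-a})$.

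Consider a box $I\times I'\times H\times H'$ with $I\neq I'$ and $H\neq H'$. By smoothness, both $p_2$ and $p_1\otimes p_1$ vary by $O(1/m)$ on this box. Their averages over the box differ by
\[
\frac{n^2\,\mathrm{Cov}(N_{IH},N_{I'H'})}{|I|\,|I'|\,|H|\,|H'|}=O(m^4n^{-a}).
\]
The remaining boxes have total volume $O(1/m)$, and both kernels are bounded. So $\kappa(Q_n)=O(1/m+m^4n^{-a})=O(n^{-a/5})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_g}]
Let $b$ be the Lipschitz constant of $\log(-g')$. In the notation of Definition \ref{def_g}, $|\log(w_{m+1}/w_m)|\leqslant b/n$. The probability of $\pi$ is proportional to $\prod_iw_{V_i}$, where $V_i=i-1+|\{j>i:\pi(j)<\pi(i)\}|$. Exchanging two adjacent values changes a single $V_i$ by one. If $\pi(i)<\pi(i+1)$, then exchanging positions $i$ and $i+1$ replaces $(V_i,V_{i+1})$ by $(V_{i+1},V_i+1)$. Hence $\mathrm{PERM}(g,n)$ is $b$-smooth.

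Fix $j$, and let $Y_i=i+j-nF_\sigma(\frac in,\frac jn)\geq i$. As observed in \cite[Lemma 3.2]{JR}, given $\sigma(1),\dots,\sigma(i-1)$, the increment $Y_i-Y_{i-1}$ is Bernoulli with mean $g(\frac{Y_{i-1}}n)/g(\frac{i-1}n)$. On $\{i-1,\dots,n\}$, the map $y\mapsto y+g(\frac yn)/g(\frac{i-1}n)$ has increments $1-w_y/g(\frac{i-1}n)\in[0,1]$. By the law of total variance, $\Var Y_i\leqslant\Var Y_{i-1}+1/4$. Thus $\Var F_\sigma(\frac in,\frac jn)\leqslant1/(4n)$.

The kernel \eqref{eq_fg} is symmetric. So $\rho(\mu_g)=0$ would force $f_g\equiv1$, and then $-g'(y)=f_g(0,y)=1$, which we excluded. Cutoff now follows from Theorem \ref{thm_permuton}.

We turn to \eqref{eq_band}. Let $\beta\geq2$ and $a(x)=1-e^{-\beta x}$. For the Mallows model \eqref{eq_fg} reads
\[
f_\beta(x,y)=\frac{\beta\,a(1)\,e^{-\beta(x+y)}}{\big(a(1)-a(x)a(y)\big)^2}=\frac{\beta\,a(1)}{\big(2\cosh\frac{\beta(x-y)}2-e^{-\beta(x+y)/2}-e^{-\beta(2-x-y)/2}\big)^2}.
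\]
Expanding the first form in powers of $a(x)a(y)$ shows that the kernel is positive semidefinite. Hence
\begin{equation}\label{eq_var}
1-\rho(\mu_\beta)=\min_\phi\ \frac12\iint f_\beta(x,y)\big(\phi(x)-\phi(y)\big)^2\,\mathrm dx\,\mathrm dy ,
\end{equation}
where $\phi$ is real, of mean zero and of norm $1$.

Let $\varphi(z)=(2\cosh\frac z2)^{-2}$ be the logistic density, whose variance is $\pi^2/3$. The second form shows that $\beta^{-1}f_\beta(x,x+z/\beta)\to\varphi(z)$ for $x\in(0,1)$, which is the band structure found in \cite{JR}. It also gives
\begin{equation}\label{eq_fbounds}
a(1)\,\beta\,\varphi(\beta(x-y))\leqslant f_\beta(x,y)\leqslant4\beta e^{-\beta|x-y|}.
\end{equation}
Taking $\phi(x)=\sqrt2\cos\pi x$ in \eqref{eq_var} and using dominated convergence, we get
\[
\limsup_{\beta\to\infty}\beta^2(1-\rho(\mu_\beta))\leqslant\frac12\cdot\frac{\pi^2}3\cdot\pi^2=\frac{\pi^4}6 .
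\]

For the reverse inequality we use a compactness argument in the spirit of \cite{BBM}. Let $\phi_\beta$ be a minimizer in \eqref{eq_var}. By \eqref{eq_fbounds} and the bound just proved,
\[
\iint_{|x-y|\leqslant2/\beta}\big(\phi_\beta(x)-\phi_\beta(y)\big)^2\,\mathrm dx\,\mathrm dy=O(\beta^{-3}).
\]
Average $\phi_\beta$ over $\lceil\beta\rceil$ equal intervals and interpolate linearly. By the last display, the result is bounded in $H^1(0,1)$ and lies within $O(1/\beta)$ of $\phi_\beta$ in $L^2$. So every sequence $\beta\to\infty$ has a subsequence along which $\phi_\beta\to\phi$ in $L^2$, where $\phi\in H^1(0,1)$ has mean zero and norm $1$.

For each $z$, the functions $\beta(\phi_\beta(\cdot+z/\beta)-\phi_\beta)$ converge to $z\phi'$ as distributions on $(0,1)$. We combine the lower bound in \eqref{eq_fbounds} with lower semicontinuity of the $L^2$ norm, Fatou's lemma and the Poincar\'e inequality on $[0,1]$. Along the subsequence this gives
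\[
\liminf\beta^2(1-\rho(\mu_\beta))\geq\frac12\int z^2\varphi(z)\,\mathrm dz\int_0^1\phi'(x)^2\,\mathrm dx\geq\frac{\pi^4}6 .
\]
Thus $\beta^2(1-\rho(\mu_\beta))\to\pi^4/6$, which is \eqref{eq_band}.
\end{proof}

\end{document}
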